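\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Projection theorems for analytic families]{Projection theorems for analytic families\\ with one-dimensional fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fibers of an analytic family of submersions generate a Carnot--Carath\'eodory metric, of Hausdorff dimension $Q$, say. We first prove, with no transversality or curvature assumption, that a set of dimension greater than $Q-1$ in this metric has an image of positive measure for almost every parameter. For holomorphic families $Q-2$ suffices. These are the exact thresholds whenever the fibers are real, respectively complex, curves. We next characterize the analytic families with one-dimensional fibers that satisfy Marstrand's theorem in its usual form. Third, we apply this to families induced by Lie group actions. The main tool is a quantitative absolute continuity theorem for matrix-valued measures whose divergence along H\"ormander vector fields is bounded.
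\end{abstract}

\maketitle

\section{Introduction}

Marstrand \cite{Mar} and Mattila \cite{Mat} proved that almost every orthogonal projection of a Borel set $A\subset\R^n$ onto an $m$-plane has Hausdorff dimension $\min\{m,\dim A\}$, and has positive measure if $\dim A>m$. Peres and Schlag \cite{PS} extended this to nonlinear families that satisfy a transversality condition. Transversality requires at least $m$ parameters, and it can fail no matter how many parameters there are.

The study of smaller, \emph{restricted} families goes back to \cite{JJLL,FO}. For linear projections onto the osculating spaces of a nondegenerate curve, the dimension statement was proved by decoupling in \cite{G6,GGW}. The positive measure statement for these families was proved for planes in $\R^3$ in \cite{G6}, and recently in all dimensions by Jeon and Oh \cite{JO}. Du \cite{Du} has proposed a conjecture for arbitrary analytic curves of linear maps. Fractal sets of directions are treated in \cite{CSWZ}.

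Less is known about nonlinear families. Zahl \cite{Zahl} proved dimension estimates for nondegenerate real-valued families, and Greenleaf, Palsson, Pham and Psaromiligkos \cite{GPPP} replaced transversality by a rank condition on a Fourier integral operator. Harris \cite{Har} showed that subsets of the first Heisenberg group of dimension greater than $3$ have vertical projections of positive area, as conjectured in \cite{BDFMT}.

Iseli and Lukyanenko \cite{IL} considered families $(g,p)\mapsto\pi(gp)$, where a Lie group $G$ acts on a manifold $N$ and $\pi:N\to M$ is a fixed map. They asked which of these families satisfy projection theorems, and suggested that invariant fibers should be the only obstruction. Using transversality, they confirmed this for one-parameter groups of M\"obius and projective transformations of the plane. Here we answer their question, as far as Marstrand's theorem is concerned, for analytic submersions with one-dimensional fibers. The dimension of $N$ and the number of parameters are arbitrary, and no group is needed.

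\subsection{Analytic families and their intrinsic metric}
Let $\Lambda$, $N$, $M$ be real-analytic manifolds, with $\Lambda$ and $N$ connected. Write $n=\dim N$, $m=\dim M$ and $e=n-m$, and assume $m,e\ge1$. An \emph{analytic family} is an analytic map $\Pi:\Lambda\times N\to M$ such that each $\Pi_\lambda=\Pi(\lambda,\cdot)$ is a submersion. It is \emph{holomorphic} if the three manifolds are complex and $\Pi$ is holomorphic. All dimensions are real dimensions. Throughout the paper,
\[
c=1\ \text{ in general},\qquad c=2\ \text{ for holomorphic families}.
\]
Thus $e=c$ means that the fibers are real, respectively complex, curves. Put
\[
K_\lambda(p)=\ker d_p\Pi_\lambda,\qquad V(p)=\operatorname{span}\{K_\lambda(p):\lambda\in\Lambda\}\subset T_pN .
\]

\begin{definition}
The family is \emph{regular} if $V^1=V$ and $V^{j+1}=V^j+[V,V^j]$ all have constant rank, and $V^j=TN$ for large $j$. In this case $\dim_V$ denotes Hausdorff dimension for the Carnot--Carath\'eodory metric of $V$, and, with $V^0=0$,
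\[
Q=\dim_VN=\sum_{j\ge1} j\,(\operatorname{rank}V^j-\operatorname{rank}V^{j-1}).
\]
\end{definition}

Regularity is a mild condition. The ranks are always locally constant on a dense open set. On each component of this set, either the family is regular, or all fibers are tangent to one foliation of positive codimension. In the second case, a null set of leaves in a foliated chart can have full dimension, and all of its images are null.

\subsection{Results}
Our main result says that the positive measure theorem always holds, provided that dimension is measured in the intrinsic metric.

\begin{theorem}\label{thm:main}
Let $\Pi$ be a regular analytic family and $A\subset N$ a Borel set.
\begin{enumerate}[label=(\arabic*)]
\item If $\dim_VA>Q-c$, then $\Pi_\lambda(A)$ has positive measure for almost every $\lambda$.
\item If $\dim_VA<Q-e$, then $\Pi_\lambda(A)$ has measure zero for every $\lambda$.
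\item If $V=TN$, then $\dim\Pi_\lambda(A)\ge\min\{m,\dim A-(e-c)\}$ for almost every $\lambda$.
\end{enumerate}
\end{theorem}

Part (2) is elementary. It shows that the threshold in (1) is exact for \emph{every} regular family with $e=c$. The hyperplane case of \cite{GGW,JO} for analytic curves is a special case of the theorem. So is Harris's theorem, which we thereby extend to all Carnot groups (Example \ref{ex:carnot}).

We say that $\Pi$ \emph{satisfies Marstrand's theorem} if, for every Borel set $A\subset N$ and almost every $\lambda$, the image $\Pi_\lambda(A)$ has dimension $\min\{m,\dim A\}$, and has positive measure when $\dim A>m$. Here the metrics are Riemannian.

\begin{theorem}\label{thm:char}
An analytic family with one-dimensional fibers satisfies Marstrand's theorem if and only if both of the following hold:
\begin{enumerate}[label=(\arabic*)]
\item $V(p)=T_pN$ for some $p\in N$;
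\item no analytic submanifold $S\subset N$ with $\dim S<n$ satisfies $V(p)\subset T_pS$ for all $p\in S$.
\end{enumerate}
\end{theorem}

Condition (2) excludes the obstruction expected in \cite{IL}. Condition (1) follows from (2) in the plane, but is an additional requirement from dimension three on (Example \ref{ex:contact}). For transitive actions the criterion is as follows.

\begin{theorem}\label{thm:group}
Let a connected Lie group $G$ act analytically and transitively on $N$. Let $S_0\subset N$ be a closed null set, and let $\pi:N\setminus S_0\to M$ be an analytic submersion with one-dimensional fibers. Consider the family $\Pi(g,p)=\pi(gp)$ on its domain.
\begin{enumerate}[label=(\arabic*)]
\item If the identity component of the stabilizer of a point acts irreducibly on the tangent space, then $\Pi$ satisfies Marstrand's theorem, whatever $\pi$ is.
\item If $S_0=\emptyset$, then $\Pi$ satisfies Marstrand's theorem if and only if $\ker d\pi$ lies in no proper $G$-invariant distribution.
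\end{enumerate}
The same holds for holomorphic actions of complex groups when $\pi$ is holomorphic and its fibers are complex curves.
\end{theorem}

Part (1) covers the M\"obius and projective groups in every dimension, and the isometry groups of all irreducible symmetric spaces.

\subsection{Methods}
We use neither decoupling nor Kakeya estimates. A point $p\in N$ is viewed as the graph of $\lambda\mapsto\Pi_\lambda(p)$, and the proof has two steps.
\begin{itemize}[itemsep=2pt]
\item Theorem \ref{thm:hor} shows that a measure swept out by graphs is absolutely continuous, with a logarithmic modulus, wherever their directions span a given H\"ormander distribution. For the Euclidean structure, results of this kind are due to Alberti, Cs\"ornyei and Preiss \cite{ACP}, De Philippis and Rindler \cite{DR}, and Serre \cite{Ser}. A qualitative result for Carnot groups is in \cite{DMMPR}. Our proof is a martingale argument, related to the square function criteria of \cite{FKP}.
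\item Proposition \ref{prop:quant} applies this in every cube of the intrinsic metric. Wherever the directions fail to span, the conditional measure on the fiber concentrates near an algebraic hypersurface. For a measure of dimension greater than $Q-c$, this cannot happen at too many scales. The dichotomy is modelled on the broad--narrow analysis of Bourgain and Guth \cite{BG}.
\end{itemize}
No loss depending on the finest scale occurs in either step, which is why we obtain positive measure and not only full dimension.

\subsection{Future directions}
When $e>c$, the threshold $Q-c$ is attained by some families (Example \ref{ex:lines}), but it is not optimal for all of them. In particular, we do not settle Du's conjecture for higher-dimensional fibers. The notion of projection theorems in \cite{IL} also includes exceptional set estimates, nonempty interior and the Besicovitch--Federer theorem. We do not address these.

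\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the tools that we need. Section \ref{sec:hor} proves the absolute continuity theorem. Section \ref{sec:main} proves Theorem \ref{thm:main}. Section \ref{sec:groups} proves Theorems \ref{thm:char} and \ref{thm:group}.

\section{Preliminaries}\label{sec:prelim}

We write $|E|$ for Lebesgue measure. Inequalities between symmetric matrices are inequalities between quadratic forms.

\subsection{H\"ormander systems}\label{sub:hor}
Let $U\subset\R^d$ be bounded and open, let $F\subset U$ be compact, and fix open sets $F\subset U_1\Subset U_2\Subset U$. Let $X_1,\dots,X_q$ be smooth vector fields on $U$. List their commutators of length at most $J$ as $Z_1,\dots,Z_\nu$, and write $|i|$ for the length of $Z_i$. Assume that the $X_\alpha$ are bounded in every $C^l(U)$, and that $\max|\det(Z_{i_1},\dots,Z_{i_d})|$ has a positive lower bound on $U$.

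Constants that depend only on these bounds, on $q,J$ and on the sets above are called \emph{admissible}. In this subsection and in Section \ref{sec:hor}, implicit constants are admissible.

Let $\dist(x,x')$ be the infimum of all $\ell$ such that $x$ and $x'$ are joined in time one by a path with velocity $\sum a_i(t)\ell^{|i|}Z_i$, where $\sum a_i^2<1$. This is a metric, and $B(x,\ell)$ denotes its balls. Let $\B$ be the Euclidean unit ball. The next lemma is due to Nagel, Stein and Wainger \cite{NSW}; see \cite[Theorem 4.1]{Str} for the dependence of the constants.

\begin{lemma}\label{lem:nsw}
For $y\in U_2$ and $\ell$ below an admissible constant, $|B(y,2\ell)|\lesssim|B(y,\ell)|$. There is a diffeomorphism $\Phi=\Phi_{y,\ell}$ of $\B$ onto an open subset of $B(y,\ell)$ with $\Phi(0)=y$ and $|\det D\Phi|\approx|B(y,\ell)|$. The fields $Y_i=\Phi^*(\ell^{|i|}Z_i)$ satisfy $\|Y_i\|_{C^l(\B)}\lesssim_l1$ and $\max|\det(Y_{i_1},\dots,Y_{i_d})|\gtrsim1$.
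\end{lemma}

We note two consequences. First, for each $t\in(0,1)$ we have $B(y,\xi\ell)\subset\Phi(t\B)$ once $\xi$ is small. Fix an admissible $\xi$ that works for $t=\frac14$. Second, the identity
\[
\dv Y_i+Y_i\log|\det D\Phi|=\ell^{|i|}(\dv Z_i)\circ\Phi
\]
shows that the derivatives of $\log|\det D\Phi|$ of every positive order are bounded.

A \emph{bump of size $S$ on $\Phi(t\B)$} is a function $\varphi$ that vanishes outside $\Phi(t\B)$ and satisfies $\|\varphi\circ\Phi\|_{C^l}\lesssim_lS$ for all $l$. Equivalently, each of its iterated derivatives along the fields $\ell^{|i|}Z_i$ is $O(S)$. For $t\le\frac34$, such a function is $O(S/\ell)$-Lipschitz for $\dist$.

\subsection{Privileged coordinates and cubes}\label{sub:priv}
Let $V$ be the distribution of a regular family, and write $B_V(p,r)$ for its Carnot--Carath\'eodory balls. Near a point $p_0$, choose an analytic frame $E_1,\dots,E_n$ and weights $\omega_1\le\dots\le\omega_n$ such that the $E_i$ with $\omega_i\le j$ span $V^j$. Then $Q=\sum\omega_i$. Put
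\[
\exp_p(z)=\exp\Big(\sum z_iE_i\Big)(p),\qquad \Delta_rz=(r^{\omega_1}z_1,\dots,r^{\omega_n}z_n).
\]
The following facts hold uniformly for $p$ near $p_0$ and small $r$.
\begin{enumerate}[label=(P\arabic*),itemsep=2pt]
\item We have $B_V(p,r)\subset\exp_p(\Delta_{C_0r}[-1,1]^n)$ and $|B_V(p,r)|\approx r^Q$.
\item Write a section $Y$ of $V$ in the coordinates $\exp_p$. Then the Taylor series of its $i$-th component has no term of weighted degree less than $\omega_i-1$. Hence $\Delta_r^*(rY)$ extends analytically to $r=0$, jointly in $p$ and in any analytic parameters of $Y$. If some sections span $V$ near $p$, then their limits at $r=0$ are bracket generating at the origin.
\item Let $b\ge4$, let $r_0$ be small, and put $r_i=r_0b^{-i}$. A neighborhood of $p_0$ has nested Borel partitions $\mathcal D_0,\mathcal D_1,\dots$ such that each \emph{cube} $I\in\mathcal D_i$ near $p_0$ has a center $p_I$ with $B_V(p_I,r_i/10)\subset I\subset B_V(p_I,r_i)$.
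\end{enumerate}
For (P1) and (P2) see \cite{Bel} and \cite[Ch.~2]{Jean}. For (P3) see \cite{KRS}. In the holomorphic case we use a holomorphic frame and complex coordinates.

\subsection{Two algebraic lemmas}
The first lemma is a standard finiteness argument; compare \cite{DD}.

\begin{lemma}\label{lem:noether}
Let $F(t,v)=\sum_\alpha v^\alpha F_\alpha(t)$ be the germ at $(t_0,0)$ of a vector-valued real or complex analytic map. There are $d_0\ge1$ and scalar analytic germs $R_\alpha(t,v)$, vanishing to order at least $d_0+1$ on $\{v=0\}$, such that
\[
F(t,v)=F_0(t)+\sum_{1\le|\alpha|\le d_0}\big(v^\alpha+R_\alpha(t,v)\big)F_\alpha(t).
\]
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the Noetherian local ring of analytic germs at $(t_0,0)$, and let $\mathfrak v$ be the ideal generated by the coordinates of $v$. Say $F\in\mathcal O^m$. The submodule $\mathcal M$ generated by all $F_\alpha$ with $\alpha\ne0$ is generated by those with $|\alpha|\le d_0$, for some $d_0$. By Taylor's formula, $F-\sum_{|\alpha|\le d_0}v^\alpha F_\alpha$ lies in $\mathfrak v^{d_0+1}\mathcal M+\mathfrak v^l\mathcal O^m$ for every $l$. By Krull's intersection theorem, it lies in $\mathfrak v^{d_0+1}\mathcal M$.
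\end{proof}

Let $\mathcal P$ be the set of polynomials of degree at most $d_0$ whose coefficient vector has length one. These are real polynomials on $\R^e$ if $c=1$, and complex polynomials on $\C^{e/2}=\R^e$ if $c=2$.

\begin{lemma}\label{lem:poly}
There is $C=C(e,d_0)$ with the following property. For every $b\ge4$ there is $\eta_b>0$ such that, for all $P\in\mathcal P$, the set $\{u\in[-1,1]^e:|P(u)|\le\eta_b\}$ is covered by $Cb^{e-c}$ balls of radius $1/b$.
\end{lemma}

\begin{proof}
The zero set of $P_0\in\mathcal P$ has codimension at least $c$. By Wongkew's volume estimate \cite{Won}, the $1/b$-neighborhood of its intersection with $[-1,1]^e$ is covered by $Cb^{e-c}$ such balls. This neighborhood contains the set in question whenever $P$ is close to $P_0$ and $\eta_b$ is small. Now use the compactness of $\mathcal P$.
\end{proof}

\section{Measures with bounded horizontal divergence}\label{sec:hor}

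In this section we work in the setting of \S\ref{sub:hor}. Admissible constants may also depend on the number $R$ below.

\begin{theorem}\label{thm:hor}
Let $\rho$ be a probability measure on $F$, and let $\sigma$ be a measure on $F$ of mass at most $R$. Let $W$ be a Borel field of symmetric $q\times q$ matrices with $0\le W\le R\id$. Suppose that
\begin{equation}\label{eq:div}
\Big|\int\sum_\alpha W_{\alpha\beta}\,X_\alpha\varphi\,d\rho\Big|\le\int|\varphi|\,d\sigma
\qquad\text{for all $\beta$ and all $\varphi\in C_c^\infty(U)$.}
\end{equation}
Then, for $0<\eta\le1$ and every Borel set $E$ with $|E|\le\frac12$,
\[
\rho\big(E\cap\{W\ge\eta\id\}\big)\lesssim\eta^{-1}\big(\log(1/|E|)\big)^{-1/8}.
\]
In particular, $\rho$ is absolutely continuous on $\{\det W>0\}$.
\end{theorem}

We will show that the oscillation of $\rho$ at one scale is controlled by that of $W$, and that the oscillations of $W$ are square summable over all scales. A martingale then converts this into a density bound.

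For a ball $B$ of radius $r(B)$, define
\[
\operatorname{osc}(B)=\sup_g\Big\|\int gW\,d\rho\Big\|.
\]
The supremum is over all $r(B)^{-1}$-Lipschitz functions $g$ on $(U,\dist)$ that vanish outside $B$ and satisfy $|g|\le1$ and $\int g\,d\rho=0$.

\begin{lemma}\label{lem:onescale}
Let $\Phi=\Phi_{y,\ell}$, and let $B\supset B(y,\ell)$ be a ball of radius $2\ell$. Suppose that
\[
\int_{B(y,\xi\ell)}W\,d\rho\ge\vartheta\rho(B)\id
\]
for some $0<\vartheta\le1$. If $\varphi$ is a bump of size $1$ on $\Phi(\frac14\B)$ with $\int\varphi\,dx=0$, then
\[
\Big|\int\varphi\,d\rho\Big|\lesssim\vartheta^{-1}\big(\operatorname{osc}(B)+\ell\,(\rho+\sigma)(B)\big).
\]
\end{lemma}

\begin{proof}
We may assume $\rho(B)>0$. A smooth function of integral zero supported in $\frac14\overline\B$ is the divergence of a field supported in $\frac12\B$, with corresponding $C^l$ bounds. Apply this to $(\varphi\circ\Phi)|\det D\Phi|$, and expand the resulting field in the $Y_i$. This writes $\varphi$ as a sum of terms $(\ell^{|i|}Z_i)^*\psi$, where each $\psi$ is a bump of size $1$ on $\Phi(\frac12\B)$ and $*$ is the adjoint for Lebesgue measure. Each $(\ell^{|i|}Z_i)^*$ is a signed sum of nonempty products of the operators $(\ell X_\alpha)^*=-\ell X_\alpha-\ell\dv X_\alpha$, and these operators preserve bumps. Hence $\varphi=\sum_\alpha(\ell X_\alpha)^*\psi_\alpha$ for bumps $\psi_\alpha$ of size $1$ on $\Phi(\frac12\B)$, and
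\[
\int\varphi\,d\rho=-\sum_\alpha\int\ell X_\alpha\psi_\alpha\,d\rho+O(\ell\rho(B)).
\]

Let $0\le\varphi_0\le1$ be a bump of size $1$ on $\Phi(\frac34\B)$ that equals $1$ on $\Phi(\frac12\B)$. Write $\bar h=\int h\varphi_0\,d\rho/\int\varphi_0\,d\rho$. By hypothesis $\overline W\ge\vartheta\id$, so the functions $\chi_\beta=\sum_\alpha(\overline W^{-1})_{\beta\alpha}\psi_\alpha$ are bumps of size $\vartheta^{-1}$. Put $g_{\alpha\beta}=\ell X_\alpha\chi_\beta$. Then $\sum_\alpha\ell X_\alpha\psi_\alpha=\sum_{\alpha,\beta}\overline W_{\alpha\beta}g_{\alpha\beta}$, while \eqref{eq:div} gives
\[
\Big|\int\sum_{\alpha,\beta}W_{\alpha\beta}\,g_{\alpha\beta}\,d\rho\Big|\lesssim\vartheta^{-1}\ell\sigma(B).
\]
It remains to bound the terms
\[
\int(W_{\alpha\beta}-\overline W_{\alpha\beta})g_{\alpha\beta}\,d\rho=\int W_{\alpha\beta}\,(g_{\alpha\beta}-\overline{g_{\alpha\beta}}\,\varphi_0)\,d\rho,
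\]
where the equality uses $g_{\alpha\beta}\varphi_0=g_{\alpha\beta}$. The last factor is a bump of size $\vartheta^{-1}$ whose $\rho$-integral vanishes. So each term is $O(\vartheta^{-1}\operatorname{osc}(B))$.
\end{proof}

Fix a small admissible $\ell_0$ and put $\ell_j=2^{-j}\ell_0$. Let $\mathcal B_j$ consist of the balls of radius $2\ell_j$ centered at the points of a maximal $\ell_j$-separated subset of $U_2$. Let $\mathcal B$ be the disjoint union of the $\mathcal B_j$. With the convention $0/0=0$, put
\[
\mathcal E(B)=\frac{\operatorname{osc}(B)^2}{\rho(3B)}+r(B)\,(\rho+\sigma)(B).
\]

\begin{lemma}\label{lem:bessel}
We have $\sum_{B\in\mathcal B}\mathcal E(B)\lesssim1$.
\end{lemma}

\begin{proof}
Each $\mathcal B_j$ has bounded overlap, which takes care of the second term. For each $B$, choose a function $g_B$ as in the definition of $\operatorname{osc}(B)$. If $B'$ meets $B$ and $r(B')\le r(B)$, then $B'\subset3B$. Since $g_B$ is Lipschitz and $g_{B'}$ has mean zero,
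\[
|\langle g_B,g_{B'}\rangle_{L^2(\rho)}|\le\frac{r(B')}{r(B)}\,\rho(B').
\]
Moreover, a ball meets boundedly many balls of each larger radius. Therefore $\sum_{B'}|\langle g_B,g_{B'}\rangle|\lesssim\rho(3B)$, and so $\|\sum t_Bg_B\|^2_{L^2(\rho)}\lesssim\sum t_B^2\rho(3B)$ for all finitely supported real sequences $(t_B)$. By duality,
\[
\sum_B\frac{|\langle h,g_B\rangle|^2}{\rho(3B)}\lesssim\|h\|_{L^2(\rho)}^2 .
\]
Apply this to the entries of $W$, and take the supremum over the $g_B$.
\end{proof}

We now construct the martingale. Let $\tau_0,\tau_1,\dots$ be independent random vectors in $\R^\nu$ with a common smooth density supported in $\{|\tau|<\varepsilon_0\}$, where $\varepsilon_0$ is small and admissible. For $x\in U_1$ put
\[
\Theta_j=\exp\Big(\sum_i\tau_{j,i}\,\ell_j^{|i|}Z_i\Big),\qquad
\Psi_j=\lim_{l\to\infty}\Theta_j\circ\dots\circ\Theta_l,\qquad x_j=\Psi_j(x).
\]
Then $x_j=\Theta_j(x_{j+1})$, and both $x$ and $x_{j+1}$ lie within distance $2\varepsilon_0^{1/J}\ell_j<\xi\ell_j$ of $x_j$. The $\sigma$-algebras $\mathcal F_j$ generated by $(\tau_0,\dots,\tau_{j-1},x_j)$ therefore increase, and $x=\lim x_j$ is measurable for their limit. Let $B_j$ be the first ball of $\mathcal B_j$ that contains $B(x_j,\ell_j)$.

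Write $\PP$ for the law of $(x,\tau_0,\tau_1,\dots)$ when $x$ has law $\rho$ and is independent of the $\tau_j$. Write $\LL$ for the finite measure obtained by replacing $\rho$ with Lebesgue measure on $U_1$. We take $\ell_0$ so small that $x_j\in U_2$, and that $3B_j\subset U_1$ whenever $3B_j$ meets $F$.

\begin{lemma}\label{lem:kernel}
Under $\LL$, the point $x$ has a conditional density $\kappa_j$ given $\mathcal F_j$, and
\[
L_j:=\frac{d\PP}{d\LL}\Big|_{\mathcal F_j}=\int\kappa_j\,d\rho,\qquad
W_j:=\E_\PP[W(x)\mid\mathcal F_j]=\frac1{L_j}\int\kappa_jW\,d\rho .
\]
Almost surely, if $3B_j$ meets $F$, then $\kappa_j$ and $\kappa_{j+1}$ vanish outside $B(x_j,\xi\ell_j)$ and are bumps of size $|B_j|^{-1}$ on $\Phi_{x_j,\ell_j}(\frac14\B)$.
\end{lemma}

\begin{proof}
Work in the chart $\Phi=\Phi_{y,\ell_j}$. For $u$ and $\tau$ near zero, a fixed $d\times d$ minor of the derivative of $\tau\mapsto\exp(\sum\tau_iY_i)(u)$ is bounded below. By the inverse function theorem and a change of variables, $\Theta_j(u)$ has a density $g(\cdot,u)$ that is smooth in both arguments, with admissible bounds.

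In the same chart, $\Theta_{j+l}$ is the time-one flow of $\sum_i\tau_{j+l,i}2^{-l|i|}Y_i$. It differs from the identity by $O(2^{-l}\varepsilon_0)$ in each $C^k(\frac12\B)$ norm. Hence $\Psi_{j+1}$ is smooth on $\frac14\B$, with admissible bounds.

Given $x=\Phi(u)$, the density of $x_j$ at $y$ is therefore
\[
k_j(y,x)=|\det D\Phi(0)|^{-1}\,\E\,g(0,\Psi_{j+1}(u)).
\]
As a function of $x$, this is a bump of size $|B(y,\ell_j)|^{-1}$. The pair $(x,x_j)$ is independent of $\tau_0,\dots,\tau_{j-1}$. So Bayes' formula gives the stated identities, with
\[
\kappa_j=k_j(x_j,\cdot)\Big/\int_{U_1}k_j(x_j,x')\,dx'\quad\text{on }U_1 .
\]
The denominator is the $\LL$-density of $x_j$. When $3B_j$ meets $F$ it is comparable to $1$, because $\Psi_j$ is $C^1$-close to the identity. The assertion about $\kappa_{j+1}$ follows from the description of bumps by their derivatives along the fields $\ell^{|i|}Z_i$.
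\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hor}]
Let $H$ be large and put $\theta=(\log H)^{-1/8}$. We claim that
\begin{equation}\label{eq:claim}
\PP\big(\sup\nolimits_jL_j>H,\ \text{and } W_j\ge\theta\id\text{ for all }j\big)\lesssim\theta .
\end{equation}

We first explain why this suffices. The least eigenvalue is a concave function of a symmetric matrix. Conditioning at the first time when $W_j\ge\theta\id$ fails, we get
\[
\PP\big(W(x)\ge\eta\id,\ \text{and }W_j\ge\theta\id\text{ fails for some }j\big)\le\theta/\eta .
\]
Next, the restriction of $\PP$ to $\{\sup_jL_j\le H\}$ is at most $H\LL$ on each $\mathcal F_j$, and hence on their limit. Thus \eqref{eq:claim} gives $\rho(E\cap\{W\ge\eta\id\})\lesssim\theta/\eta+H|E|$. Taking $H=|E|^{-1/2}$, or letting $H\to\infty$ if $|E|=0$, proves the theorem.

\smallskip
\emph{Good steps.} Put $D_j=\rho(3B_j)/|B_j|$. By Lemma \ref{lem:kernel}, there is an admissible $C_1\ge1$ with $\kappa_j,\kappa_{j+1}\le C_1/|B_j|$ on $F$. Hence $L_j,L_{j+1}\le C_1D_j$ and $L_0\lesssim1$. Given a level $a>0$, call $j$ \emph{good} if
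\[
D_j\le a/\theta\qquad\text{and}\qquad\int_{B(x_j,\xi\ell_j)}W\,d\rho\ge C_1^{-1}\theta a|B_j|\id .
\]
This event is in $\mathcal F_j$. If $j$ is good, Lemma \ref{lem:onescale} applies to $|B_j|(\kappa_{j+1}-\kappa_j)$ with $\vartheta=\theta^2/C_1$. Together with the trivial bound, it gives
\[
|L_{j+1}-L_j|\lesssim\min\Big\{\frac a\theta,\ \frac{\operatorname{osc}(B_j)+\ell_j(\rho+\sigma)(B_j)}{\theta^2|B_j|}\Big\}.
\]
Using $\rho(3B_j)\le a|B_j|/\theta$, we obtain
\begin{equation}\label{eq:step}
|L_{j+1}-L_j|^2\lesssim\theta^{-5}a\,\mathcal E(B_j)/|B_j| .
\end{equation}

\smallskip
\emph{Choice of the level.} If $j$ is good, then $B_j$ belongs to
\[
\mathcal B(a)=\{B\in\mathcal B:(C_1R)^{-1}\theta a\le\rho(3B)/|B|\le a/\theta\}.
\]
There are $\gtrsim\log H/\log(1/\theta)\ge\theta\log H$ levels $a\in[H^{1/2},H/2]$ for which these collections are pairwise disjoint. By Lemma \ref{lem:bessel}, one of these levels satisfies $\sum_{\mathcal B(a)}\mathcal E(B)\lesssim(\theta\log H)^{-1}=\theta^7$. Fix it, and consider the $\LL$-martingale
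\[
A_i=\sum_{j<i,\ j\text{ good}}(L_{j+1}-L_j).
\]
Since $x\in B_j$, we have $\LL(B_j=B)\le|B|$. Doob's inequality and \eqref{eq:step} now give
\begin{equation}\label{eq:doob}
\LL\big(\sup\nolimits_i|A_i|\ge a/2\big)\lesssim a^{-2}\cdot\theta^{-5}a\cdot\theta^7=\theta^2/a .
\end{equation}

\smallskip
\emph{Stopping.} Let $T$ be the first $j$ with $L_j>2a$, and let $T'$ be the first $j$ with $D_j>a/\theta$. The weak type $(1,1)$ inequality for the maximal function of the doubling metric $\dist$ gives $\LL(T'<\infty)\lesssim\theta/a$. Hence
\[
\PP(T'<T)=\int_{\{T'<T\}}L_{T'}\,d\LL\le2a\,\LL(T'<\infty)\lesssim\theta .
\]

Suppose that the event in \eqref{eq:claim} occurs and that $T\le T'$. As $L_0\le a$, there is a last $j_0<T$ with $L_{j_0}\le a$. For $j_0\le j<T$ we have $D_j\le a/\theta$ and
\[
\int\kappa_{j+1}W\,d\rho=L_{j+1}W_{j+1}\ge\theta a\id,
\]
so $j$ is good. Therefore $A_T-A_{j_0}=L_T-L_{j_0}>a$, and we are in the event
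\[
\mathcal A=\big\{T<\infty,\ T\le T',\ \max\nolimits_{i\le T}|A_i|\ge a/2\big\}\in\mathcal F_T .
\]
On $\mathcal A$ we have $L_T\le C_1D_{T-1}\le C_1a/\theta$. By \eqref{eq:doob}, $\PP(\mathcal A)\le C_1(a/\theta)\LL(\mathcal A)\lesssim\theta$. This proves \eqref{eq:claim}.
\end{proof}

\section{Analytic families}\label{sec:main}

In this section we prove Theorem \ref{thm:main}. It follows from a local inequality that is uniform in the resolution $\delta$.

\begin{prop}\label{prop:quant}
Let $\Pi$ be regular and let $Q-c<s\le Q$. Every point of $\Lambda\times N$ has a compact neighborhood $\Lambda_0\times N_0$ for which there is a constant $C$ with the following property. Let $0<\delta\le1$, and let $\mu$ be a probability measure on $N_0$ such that
\[
\mu(B_V(p,r))\le C_\mu r^s\qquad\text{for all $p$ and all $r\ge\delta$.}
\]
Then, for every relatively open $E\subset\Lambda_0\times M$ with $C_\mu|E|\le\frac12$,
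\[
\int_{\Lambda_0}\mu\big\{p:\{\lambda\}\times\Pi_\lambda(B_V(p,\delta))\subset E\big\}\,d\lambda\le C\Big(\log\frac1{C_\mu|E|}\Big)^{-1/8}.
\]
\end{prop}

Fix the point $(\lambda_0,p_0)$, and use coordinates on $\Lambda$ and $M$. For holomorphic families, all coordinates and expansions below are complex, and a holomorphic vector field $X$ stands for the two real fields that correspond to $X$ and $\sqrt{-1}X$.

\subsection{The rescaled family}
Choose the frame of \S\ref{sub:priv} so that its first members span $K_{\lambda_0}$. Accordingly, write $z=(v,z')\in\R^e\times\R^m$. The coordinates $v$ have weight one. For $(\lambda,p)$ near $(\lambda_0,p_0)$, the map $z\mapsto(v,\Pi_\lambda(\exp_pz))$ is a coordinate system on a fixed neighborhood of zero. So the fibers are graphs over $v$, and $K_\lambda$ has a commuting analytic frame
\[
Y_i(\lambda)=\partial_{v_i}+k_i(\lambda,p,z)\cdot\partial_{z'} .
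\]
By (P2), the fields $Y_i^r(\lambda)=\Delta_r^*(rY_i(\lambda))$ are analytic in all variables, including at $r=0$. They still commute.

For $\zeta=(v,\zeta')$ near zero, the time-one flow of $-\sum v_iY_i^r(\lambda)$ carries $\zeta$ to a point $(0,x)$. The resulting function $x=x(\lambda,\zeta;p,r)$ is analytic near $(\lambda_0,0;p_0,0)$. It is constant along the $Y_i^r(\lambda)$, and $(v,x)$ is a coordinate system in $\zeta$. For $r>0$,
\begin{equation}\label{eq:model}
\Pi_\lambda(\exp_p\Delta_r\zeta)=\Pi_\lambda(\exp_p\Delta_r(0,x)).
\end{equation}
The right side is an injective function of $x$ whose Jacobian is comparable to $r^{Q-e}$.

For each parameter coordinate $\lambda_a$, write $\partial x/\partial\lambda_a=F_a(\lambda,x,v;p,r)$. Lemma \ref{lem:noether}, with $t=(\lambda,x,p,r)$, gives a common $d_0$ and expansions
\begin{equation}\label{eq:expand}
F_a=F_{a0}+\sum_{1\le|\alpha|\le d_0}(v^\alpha+R_{a\alpha})F_{a\alpha},
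\end{equation}
in which the $F_{a\alpha}$ do not depend on $v$. Given a small $\varepsilon>0$, define vector fields in the variables $(\lambda,x)$, with parameters $(p,r)$, by
\[
X_{a0}=\partial_{\lambda_a}+F_{a0}\cdot\partial_x,\qquad X_{a\alpha}=\varepsilon^{|\alpha|}F_{a\alpha}\cdot\partial_x\quad(1\le|\alpha|\le d_0).
\]

\begin{lemma}\label{lem:bracket}
There is a neighborhood $U$ of $(\lambda_0,0)$, independent of $\varepsilon$, on which the $X_{a\alpha}$ satisfy the assumptions of \S\ref{sub:hor}. The bounds depend on $\varepsilon$, but are uniform for $(p,r)$ near $(p_0,0)$.
\end{lemma}

\begin{proof}
By continuity, it suffices to show that the fields with $(p,r)=(p_0,0)$ are bracket generating at $(\lambda_0,0)$. Suppose that they are not. By Nagano's theorem \cite{Nag}, they are then all tangent to a submanifold of positive codimension through this point. By \eqref{eq:expand}, so is $\partial_{\lambda_a}+F_a\cdot\partial_x$ for every small $v$.

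Take the preimage of this submanifold under the submersion $(\lambda,\zeta)\mapsto(\lambda,x)$. It has positive codimension, and the fields $\partial_{\lambda_a}$ and $Y_i^0(\lambda)$ are tangent to it. Hence so are all the derivatives $\partial_\lambda^\beta Y_i^0(\lambda)$ and their brackets.

Since $\Lambda$ is connected and $\Pi$ is analytic, the sections $\partial_\lambda^\beta Y_i(\lambda_0)$ of $V$ span $V(p_0)$, and therefore span $V$ near $p_0$. By (P2), the fields $\partial_\lambda^\beta Y_i^0(\lambda_0)$ are bracket generating at $\zeta=0$. This is a contradiction.
\end{proof}

\subsection{Broad and narrow scales}
Let $\Lambda_0$ be a small closed cube centered at $\lambda_0$. Let $F\subset U$ be the product of $\Lambda_0$ and a small closed ball about zero, and let $N_0$ be a small compact neighborhood of $p_0$. We will choose the constants $b$, $\eta$, $\varepsilon$, $r_0$ in this order. The cubes are those of (P3).

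In this subsection, $\mu$ is an absolutely continuous probability measure carried by the cubes of $\mathcal D_0$ that meet $N_0$. Let $\lambda$ be uniform on $\Lambda_0$, let $p$ be an independent point with law $\mu$, and put $y=\Pi_\lambda(p)$. From now on $\PP$ and $\E$ refer to this probability space.

Let $I_i\in\mathcal D_i$ be the cube that contains $p$, and let $\mathcal G_i$ be the $\sigma$-algebra generated by $(\lambda,y,I_i)$. Let $f_i$ be the density at $y$ of $(\Pi_\lambda)_*(\mu|_{I_i})$, and define the normalized density
\[
g_i=\frac{r_i^{Q-e}f_i}{\mu(I_i)} .
\]
Note that $f_{i+1}/f_i$ is the conditional probability, given $\mathcal G_i$, of the child of $I_i$ that contains $p$.

We analyze a cube $I\in\mathcal D_i$ with the rescaled family at the base point $p_I$ and the scale $r=C_0r_i/\varepsilon$. This scale is small if $r_0$ is small in terms of $\varepsilon$. By (P1), each $p\in I$ equals $\exp_{p_I}(\Delta_r\zeta)$ with $\zeta=(v,\zeta')\in[-\varepsilon,\varepsilon]^n$. In particular, $(\lambda,x)\in F$ if $\varepsilon$ is small. Put
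\[
u=v/\varepsilon\in[-1,1]^e,\qquad w_{a0}=1,\qquad w_{a\alpha}=u^\alpha+\varepsilon^{-|\alpha|}R_{a\alpha}=u^\alpha+O(\varepsilon).
\]
For fixed $p$, the vector $u$ does not depend on $\lambda$, and the $w_{a\alpha}$ have bounded $\lambda$-derivatives. By \eqref{eq:expand},
\begin{equation}\label{eq:sheet}
\frac{\partial}{\partial\lambda_a}(\lambda,x)=\sum_{|\alpha|\le d_0}w_{a\alpha}X_{a\alpha}(\lambda,x).
\end{equation}

Let $\widetilde W$ be the block diagonal real symmetric matrix of the quadratic form
\[
t\longmapsto\sum_a\Big|\sum_\alpha\overline{t_{a\alpha}}\,w_{a\alpha}\Big|^2 .
\]
Its $a$-th block is $w_aw_a^{\mathsf T}$ in the real case. In the holomorphic case it is the sum of the two such matrices formed from $w_a$ and $\sqrt{-1}\,w_a$, regarded as real vectors. Call the index $i$ \emph{broad} if $\E[\widetilde W\mid\mathcal G_i]\ge\eta\id$, where $\widetilde W$ is formed in the cube $I_i$. Otherwise call it \emph{narrow}. These events are in $\mathcal G_i$.

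\begin{lemma}\label{lem:narrow}
There is $C_2$, independent of $b$, with the following property. For every $b\ge4$, one can choose $\eta$, $\varepsilon$ and $r_0$, independently of $\mu$, so that
\[
\E\big[(f_i/f_{i+1})^{1/2}\mid\mathcal G_i\big]^2\le
\begin{cases}C_2\,b^{e-c}&\text{if $i$ is narrow,}\\ C_2\,b^{Q}&\text{if $i$ is broad.}\end{cases}
\]
\end{lemma}

\begin{proof}
The conditional expectation equals $\sum_{I'}\PP(p\in I'\mid\mathcal G_i)^{1/2}$, where $I'$ runs over the children of $I_i$. By (P1) and (P3) there are $O(b^Q)$ children, so Cauchy--Schwarz gives the second bound.

If $i$ is narrow, then one of the blocks of $\E[\widetilde W\mid\mathcal G_i]$ has an eigenvalue below $\eta$. A corresponding unit eigenvector gives a polynomial $P\in\mathcal P$ with
\[
\E\big[|P(u)|^2\mid\mathcal G_i\big]\le2\eta+O(\varepsilon^2)\le\eta_b^2\,b^{-Q},
\]
provided that $\eta$ and $\varepsilon$ are small enough. By Chebyshev's inequality and Lemma \ref{lem:poly}, $u$ lies in a union of $O(b^{e-c})$ balls of radius $1/b$, except with conditional probability at most $b^{-Q}$.

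Consider two points of $I_i$ on the same fiber whose $u$-coordinates lie in one such ball. In the coordinates $\exp_{p_{I_i}}$, their $v$-components differ by at most $2C_0r_i/b$. The fiber is a graph over $v$ of bounded slope and is tangent to $V$. So the two points are at Carnot--Carath\'eodory distance $O(r_{i+1})$, and each ball accounts for $O(1)$ children.

Apply Cauchy--Schwarz separately to these $O(b^{e-c})$ children and to the remaining ones. The sum is at most $O(b^{e-c})^{1/2}+O(b^Qb^{-Q})^{1/2}$. None of the implicit constants depends on $b$ or $\varepsilon$, and $e\ge c$.
\end{proof}

Put $\kappa=s-(Q-c)>0$. Fix $b$ with $C_2\le b^{\kappa/4}$, and then fix $\eta,\varepsilon,r_0$ as in Lemma \ref{lem:narrow}. From now on, implicit constants may depend on these choices, but not on $\mu$ or $i$.

\begin{lemma}\label{lem:broad}
For $T\ge2$ we have $\PP(i\text{ is broad and }g_i>T)\lesssim(\log T)^{-1/8}$.
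\end{lemma}

\begin{proof}
Condition on $I_i=I$. Let $\rho$ be the law of $(\lambda,x)$, and let $W=\E[\widetilde W\mid\lambda,x]$. By \eqref{eq:model}, the pairs $(\lambda,x)$ and $(\lambda,y)$ determine each other, and the density of $\rho$ is comparable to $g_i$. So $i$ is broad exactly when $W\ge\eta\id$. Moreover, the event $g_i>T$ says that $(\lambda,x)$ lies in a certain set of Lebesgue measure $O(1/T)$.

In the real case, \eqref{eq:sheet} gives, for each index $(a,\beta)$,
\[
\int\sum_\alpha W_{a\alpha,a\beta}\,X_{a\alpha}\varphi\,d\rho
=\E\Big[w_{a\beta}\,\frac{\partial}{\partial\lambda_a}\big(\varphi(\lambda,x)\big)\Big],
\]
where the derivative is taken with $p$ fixed. In the holomorphic case, the right side is replaced by two terms of the same form, one for each of the real coordinates $\operatorname{Re}\lambda_a$ and $\operatorname{Im}\lambda_a$.

Integrate by parts over $\Lambda_0$. Since $w$ and its $\lambda$-derivatives are bounded, we obtain \eqref{eq:div}. The measure $\sigma$ is a bounded multiple of the sum of $\rho$ and the law of $(\lambda,x)$ for $\lambda$ uniform on $\partial\Lambda_0$. By Lemma \ref{lem:bracket}, Theorem \ref{thm:hor} applies with constants independent of $I$.
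\end{proof}

\subsection{Summing over scales}

\begin{proof}[Proof of Proposition \ref{prop:quant}]
Let $i_*$ be the first index with $2r_{i_*}<\delta$, so that $r_{i_*}\approx\delta$. On each cube of $\mathcal D_{i_*}$, replace $\mu$ by the multiple of Lebesgue measure that has the same mass. A ball $B_V(p,\delta)$ contains the cube of $\mathcal D_{i_*}$ through $p$. It therefore suffices to bound $\PP((\lambda,y)\in E)$ for the new measure, which we again call $\mu$.

As $s\le Q$, we have $\mu(I)\lesssim C_\mu r_i^s$ for all $i$ and all $I\in\mathcal D_i$. Hence
\begin{equation}\label{eq:frost}
f_i\lesssim C_\mu\,b^{-(e-c+\kappa)i}g_i .
\end{equation}
Also, $g_i\lesssim1$ for $i\ge i_*$, because $|I_i|\approx r_i^Q$ and each fiber meets $I_i$ in a set of $e$-dimensional measure $O(r_i^e)$.

Let $\nu_i$ be the number of broad indices less than $i$. By Lemma \ref{lem:narrow} and the choice of $b$,
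\[
S_i=\Big(\frac{f_0}{f_i}\,b^{-(e-c+\kappa/4)i-Q\nu_i}\Big)^{1/2}
\]
is a nonnegative supermartingale with $S_0=1$. Let $H=b^h$ be large. Outside an event of probability at most $H^{-1/4}$, we have $S_i\le H^{1/4}$ for all $i$. Suppose that this holds and that $f_0>C_\mu H$. Then \eqref{eq:frost} gives
\begin{equation}\label{eq:grow}
g_i\gtrsim b^{\,h/2+3\kappa i/4-Q\nu_i}\qquad\text{for all }i.
\end{equation}

Since $g_i$ is eventually bounded, there is a first index $i_1$ with $Q\nu_{i_1}>(h+\kappa i_1)/4$. For $i<i_1$ and large $h$, \eqref{eq:grow} gives $g_i>b^{(h+\kappa i)/5}$. Define the events
\[
\mathcal A_i=\{i\text{ is broad and }g_i>b^{(h+\kappa i)/5}\}.
\]
We have shown that $\mathcal A_i$ occurs for $\nu_{i_1}$ indices $i<i_1$. Consequently,
\[
\sum_{i\ge0}\frac{\mathbf 1_{\mathcal A_i}}{h+i}\ge\frac{\nu_{i_1}}{h+i_1}\gtrsim1 .
\]
By Lemma \ref{lem:broad}, the left side has expectation $\lesssim\sum_i(h+i)^{-9/8}\lesssim h^{-1/8}$. Markov's inequality now yields
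\[
\PP(f_0>C_\mu H)\lesssim(\log H)^{-1/8}.
\]
There are boundedly many cubes $I_0$, so $\PP((\lambda,y)\in E,\ f_0\le C_\mu H)\lesssim C_\mu H|E|$. Take $H=(C_\mu|E|)^{-1/2}$. If this $H$ is not large, the proposition is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) By Frostman's lemma in metric spaces \cite{How}, a compact subset of $A$ carries a probability measure $\mu$ with $\mu(B_V(p,r))\lesssim r^s$, for some $s\in(Q-c,Q]$. Fix $p_0\in\operatorname{supp}\mu$. Countably many of the neighborhoods $\Lambda_0\times N_0$ of Proposition \ref{prop:quant} cover $\Lambda\times\{p_0\}$. For each of them, restrict $\mu$ to $N_0$ and normalize.

Letting $\delta\to0$ in the proposition and using outer regularity, we see that the law of $(\lambda,\Pi_\lambda(p))$ gives no mass to Lebesgue null sets. Hence $(\Pi_\lambda)_*\mu$ is absolutely continuous for almost every $\lambda\in\Lambda_0$.

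(2) Fix $\lambda$ and work in a compact subset of $N$. Each fiber that meets $B_V(p,r)$ meets $B_V(p,2r)$ in a set of $e$-dimensional measure $\gtrsim r^e$, since it is tangent to $V$. By Fubini's theorem and (P1), $|\Pi_\lambda(B_V(p,r))|\lesssim r^{Q-e}$. Now sum over a cover of $A$.

(3) Here the metric is Riemannian and $Q=n$. By (1), we may assume that $0<\dim A\le n-c$. Let $0<s_0<\dim A$, and take a measure $\mu$ on $A$ with $\mu(B(p,r))\lesssim r^{s_0}$, localized as above. For small $\kappa>0$, put $s=n-c+\kappa$ and $t=s_0-(e-c)-2\kappa$. We may assume $t>0$.

Apply Proposition \ref{prop:quant} with $C_\mu\approx\delta^{s_0-s}$ and
\[
E=\{(\lambda,y):(\Pi_\lambda)_*\mu(B(y,C\delta))>\delta^t\},
\]
where $C$ is large in terms of the Lipschitz constants of the $\Pi_\lambda$. Then $|E|\lesssim\delta^{m-t}$, so $C_\mu|E|\lesssim\delta^\kappa$. It follows that, for small $\delta$,
\[
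\PP\big((\Pi_\lambda)_*\mu(B(\Pi_\lambda(p),\delta))>\delta^t\big)\lesssim(\log(1/\delta))^{-1/8}.
\]
This is summable along $\delta_j=\exp(-(1+\kappa)^j)$. By the Borel--Cantelli lemma, for almost every $\lambda$ the measure $(\Pi_\lambda)_*\mu$ has lower local dimension at least $t/(1+\kappa)$ almost everywhere. Let $\kappa\to0$ and $s_0\to\dim A$ along sequences.
\end{proof}

We close the section with two examples.

\begin{example}\label{ex:carnot}
Let $N$ be a Carnot group of homogeneous dimension $Q$. Let $Y_\lambda$ be a connected analytic family of unit vectors that spans the first layer; a single curve is enough. The vertical projection $\Pi_\lambda$ has as its fibers the cosets $p\exp(\R Y_\lambda)$, and locally in $\lambda$ the targets can be identified analytically. Here $V$ is the horizontal distribution. So a Borel set of Carnot--Carath\'eodory dimension greater than $Q-1$ has vertical projections of positive measure for almost every $\lambda$, and $Q-1$ is sharp.
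\end{example}

\begin{example}\label{ex:lines}
Let $\Pi_\lambda(z,z')=z+\lambda z'$ on $\R^m\times\R^m$, with $\lambda\in\R$. Then $V=TN$. Let $A$ consist of the points for which $(z_1,z_1')$ lies in the four-corner Cantor set. This set has dimension $n-1$, and almost all of its images are null. So the threshold $Q-1$ cannot be lowered in general, whatever the dimension of the fibers.
\end{example}

\section{Marstrand's theorem and group actions}\label{sec:groups}

We now prove Theorems \ref{thm:char} and \ref{thm:group}. We first show that a proper distribution obstructs Marstrand's theorem even when it is not integrable. For a related compression phenomenon see \cite{Du2}.

\begin{lemma}\label{lem:cantor}
Suppose that $V$ has constant rank $d\le m$ on a nonempty open set. Then there is a compact set $A$ with $\dim\Pi_\lambda(A)<\min\{m,\dim A\}$ for every $\lambda$.
\end{lemma}

\begin{proof}
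In a coordinate ball, choose linear isometries $O(p):\R^d\to V(p)$ that depend smoothly on $p$. Let $b$ be large, let $r_i=r_0b^{-i}$ with $r_0$ small, and let $\Sigma$ be the set of points of $(10/b)\mathbb Z^d$ in the unit ball. Start from the center of the coordinate ball, and give each point $p$ of generation $i$ the children $p+r_iO(p)a$ for $a\in\Sigma$.

The children of $p$ are $10r_{i+1}$-separated, and all descendants of $p$ stay within $2r_i$ of $p$. By the mass distribution principle, the limit set $A$ has dimension at least $s=\log\#\Sigma/\log b$. Note that $s\to d$ as $b\to\infty$.

Since $O$ is Lipschitz, the descendants of $p$ lie within distance $Cr_i^2$ of the plane $p+V(p)$. As $K_\lambda(p)\subset V(p)$, their images lie within distance $C_\lambda r_i^2$ of a $(d-e)$-dimensional disk of radius $C_\lambda r_i$. So $\Pi_\lambda(A)$ is covered by $\lesssim_\lambda r_i^{-s-(d-e)}$ balls of radius $r_i^2$, and
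\[
\dim\Pi_\lambda(A)\le(s+d-e)/2 .
\]
This is less than $\min\{s,d\}$ once $|s-d|<e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
If (1) fails, apply Lemma \ref{lem:cantor} on the open set where $V$ has maximal rank. If (2) fails for a submanifold $S$, then $\Pi_\lambda|_S$ has constant rank $\dim S-1$, while $\dim S\le m$. In both cases Marstrand's theorem fails.

Conversely, assume (1) and (2). The upper bound on the dimension of the images is clear. Let $0<s<\dim A$, and let $\mu$ be an $s$-Frostman measure on $A$. Choose a connected analytic submanifold $S\subset N$ of least dimension with $\mu(S)>0$. The zero set of a nontrivial analytic function on $S$ lies in a countable union of analytic submanifolds of lower dimension, and so is $\mu$-null.

Suppose first that $\dim S=n$. By (1), there are $\lambda_1,\dots,\lambda_n$ whose kernels are independent at some point of $N$, and hence at $\mu$-almost every point. So there is a connected open set $N'$ with $\mu(N')>0$ on which $V=TN$. Apply Theorem \ref{thm:main} to $A\cap N'$. For almost every $\lambda$, the image has dimension at least $\min\{m,s\}$, and has positive measure if $s>m$.

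Suppose next that $\dim S<n$, so that $s\le m$. By (2), there is $\lambda_1$ such that $K_{\lambda_1}(p)\not\subset T_pS$ for some $p\in S$, and hence for $\mu$-almost every $p\in S$. For each such $p$, analyticity gives $K_\lambda(p)\not\subset T_pS$ for almost every $\lambda$. By Fubini's theorem, for almost every $\lambda$ the map $\Pi_\lambda|_S$ is an immersion at $\mu$-almost every point of $S$. It is then bi-Lipschitz on a set of positive $\mu$-measure, and $\dim\Pi_\lambda(A)\ge s$.

Finally, let $s\to\dim A$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
(1) Cover the domain of $\Pi$ by countably many connected open products $\Lambda'\times N'$. Let $(g,p)$ lie in one of them. By analyticity, the space $V(p)$ of the restricted family is spanned by the kernels $K_{g'}(p)$ with $g'$ in an arbitrarily small neighborhood of $g$. If $h$ fixes $p$ and is close to the identity, then $K_{g'h}(p)=(d_ph)^{-1}K_{g'}(p)$. So $V(p)$ is invariant under the identity component of the stabilizer, and hence $V(p)=T_pN$.

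Let $\mu$ be an $s$-Frostman measure on $A$. By transitivity and Fubini's theorem, $\mu(g^{-1}S_0)=0$ for almost every $g$. Each such $g$ lies in some $\Lambda'$ with $\mu(N')>0$. Apply Theorem \ref{thm:main} to the sets $A\cap N'$, and let $s\to\dim A$.

(2) In this case $V$ is the smallest $G$-invariant distribution that contains $\ker d\pi$. If $V=TN$, use Theorem \ref{thm:main}. Otherwise $V$ has constant rank at most $n-c=m$, and Lemma \ref{lem:cantor} applies.
\end{proof}

\begin{example}
Let the fibers of $\pi$ be spanned by an analytic field $Y$, and let $g_t$ be the flow of an analytic field $X$. Consider $\Pi(t,p)=\pi(g_tp)$ for small $t$. Taylor expansion in $t$ shows that $V$ is spanned by
\[
Y,\quad[X,Y],\quad[X,[X,Y]],\quad\dots
\]
So Marstrand's theorem holds locally wherever these fields span the tangent space. For instance, $\pi:\R^n\to\R^{n-1}$ may be an orthogonal projection and $g_t$ any one-parameter group of M\"obius transformations. For $n\ge3$, such a family has too few parameters to be transversal.
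\end{example}

\begin{example}
Let $\pi$ be the projection of real or complex projective space from a point $o$. Let $\Gamma$ be a connected real, respectively complex, Lie group of projective transformations. The fiber of $\Pi_g$ through $p$ is the line joining $p$ to $g^{-1}o$. If the orbit $\Gamma o$ lies in no hyperplane, then by analyticity neither does any open piece of it, and Theorem \ref{thm:main} gives Marstrand's theorem. If the orbit lies in a hyperplane, then that hyperplane is a counterexample. This extends the projective case of \cite{IL} to all dimensions. The real case can also be deduced from \cite{GGW,JO} by passing to cones.
\end{example}

\begin{example}\label{ex:contact}
Let $G$ be the group of affine maps of $\R^3$ generated by the rotations about the $z$-axis and the maps
\[
(x,y,z)\mapsto(x+a,\ y+b,\ z+t+ay-bx).
\]
Let $\pi(x,y,z)=(y,z+xy)$. The action is transitive and preserves the contact form $dz-x\,dy+y\,dx$, whose kernel is $V$. No submanifold of positive codimension has tangent spaces containing $V$. Nevertheless, Marstrand's theorem fails in every open set, by Lemma \ref{lem:cantor}. The statement that remains true is Theorem \ref{thm:main}, with $Q=4$.
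\end{example}

\end{document}
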